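# Markov equilibria on general state spaces: existence for logit and single-controller games, nonexistence for two players

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study discounted stochastic games with a Borel state space and absolutely continuous transitions. We show that the public randomization in the Nowak–Raghavan theorem can always be confined, at each state, to one connected component of Nash equilibria. The method gives stationary Markov perfect equilibria, with no public randomization, in all dynamic discrete games with logit shocks and in all single-controller games. In the other direction, we construct a two-player, two-action game with smooth data that has no Markov equilibrium, stationary or time-dependent, for any discount factors and any initial distribution.

## 1. The problem and the results

### 1.1 The model

A *standard game* consists of the following data.

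- A standard Borel state space $X$ with a probability measure $\lambda$, which may have atoms.
- Players $i=1,\dots,n$, with compact metric action spaces $A_i$ and discount factors $\beta_i\in(0,1)$. The feasible sets $A_i(x)\subseteq A_i$ are nonempty, compact and measurable in $x$. Put $A=\prod_iA_i$.
- Bounded rewards $r_i:X\times A\to\mathbb R$, measurable in $x$ and continuous in $a$.
- Transitions $Q(dy\mid x,a)=q(y\mid x,a)\lambda(dy)$. Here $q$ is jointly measurable, and $a\mapsto q(\cdot\mid x,a)$ is continuous into $L^1(\lambda)$ for each $x$.

Player $i$ maximizes $\mathbb E\sum_{t\ge0}\beta_i^tr_i(x_t,a_t)$. A strategy is *Markov* if it depends only on the date and the current state. It is *stationary* if it depends only on the current state. A *stationary Markov perfect equilibrium* (SMPE) is a stationary profile that is a Nash equilibrium from every initial state, against all history-dependent deviations.

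For bounded measurable $v:X\to\mathbb R^n$, the *auxiliary game* at $x$ has action sets $A_i(x)$ and payoffs
$$U_i(x,v,a)=r_i(x,a)+\beta_i\int v_i(y)\,Q(dy\mid x,a).$$
We extend $U=(U_i)$ to mixed profiles $\sigma\in\Delta:=\prod_i\mathcal P(A_i)$. We write $NE(x,v)$ for the set of mixed Nash equilibria of this game.

### 1.2 What was known

Nowak and Raghavan [21] proved that standard games have stationary equilibria with public randomization. For atomless $\lambda$, the public device can be replaced by memory of the previous state and actions (Barelli and Duggan [6]), or, under further conditions, of the previous state alone (Jaśkiewicz and Nowak [15]).

SMPE are known to exist under structural assumptions. One is additive rewards and additive transitions (ARAT) [14, 9]. Others restrict the transition kernel [23, 20, 10]. He and Sun [13] unified the latter through "decomposable coarser transition kernels".

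The strongest negative result is due to Levy and McLennan [18], correcting Levy [17]. It is an eight-player standard game with no SMPE. Levy [17] also gave a game with no time-dependent Markov equilibrium, but its transitions are deterministic and it is not a standard game.

To my knowledge, this left three questions unresolved.

1. **Do dynamic discrete games with logit shocks have an SMPE when the state is continuous?** This is the basic model of empirical dynamic oligopoly. Existence is known for finite or countable state spaces [1, 11]. Continuous-state versions are used in estimation [5], sometimes with existence explicitly assumed [24].
2. **Does every two-player standard game have an SMPE?**
3. **Does every standard game have a time-dependent Markov equilibrium?** Chakrabarti [8] asserted a positive answer. Barelli and Duggan [6] later found an error in that paper's proof of its semi-Markov theorem.

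We answer these questions yes, no and no.

### 1.3 New results

**Theorem 1 (one component suffices).** In every standard game there are a bounded measurable $v:X\to\mathbb R^n$ and a stochastic kernel $\nu$ from $X$ to $\Delta$ with the following properties. For every $x$, the measure $\nu_x$ is concentrated on a single connected component of $NE(x,v)$, and
$$v(x)=\int U(x,v,\sigma)\,\nu_x(d\sigma).$$

With the whole set $NE(x,v)$ in place of one component, this is the theorem of [21].

**Theorem 2 (convex components).** Let $J$ be a set of players such that $Q(\cdot\mid x,a)$ depends on $a$ only through $(a_i)_{i\in J}$. Suppose that, for all $x$ and $v$, each connected component of $NE(x,v)$ has a convex image under $(U_i(x,v,\cdot))_{i\in J}$. Then the game has an SMPE.

In particular, every standard game in which a single player controls the transitions has an SMPE, for any number of players and any rewards.

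A *logit game* is a standard game with finite sets $A_i$, modified as follows. In each period, before acting, player $i$ privately observes shocks $(\epsilon_i(a_i))_{a_i\in A_i}$. His reward is $r_i(x,a)+\tau_i\epsilon_i(a_i)$, where $\tau_i>0$. The shocks are standard Gumbel variables centered to have mean zero. They are independent of each other, of the current state and of the past, and they do not enter $Q$. A stationary strategy is now a function of $(x,\epsilon_i)$.

**Theorem 3 (logit games).** Every logit game has an SMPE in pure strategies.

No continuity in the state, uniqueness, genericity or lower bound on the $\tau_i$ is assumed.

**Theorem 4 (nonexistence).** There is a standard game with two players and action sets $\{0,1\}$, whose state space is a union of five compact intervals, with the following properties.

1. The rewards and transition densities are $C^\infty$. The densities can be taken uniformly as close to $1$ as desired.
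2. At each state, at most one player affects the transition. Player 1's reward is additive in the actions, and player 2's is additive except for one product term.
3. For all $\beta_1,\beta_2\in(0,1)$ and every initial distribution, there is no Nash equilibrium in Markov strategies. This holds even if only Markov deviations are allowed.
4. There is no stationary Nash equilibrium for the long-run average reward.

Thus the assertion in [8] is false for strategies that depend on the date and the current state. Theorems 2 and 4 also show that one controller guarantees existence, while two do not.

### 1.4 The method

Our Young-measure formulation follows Dufour and Prieto-Rumeau [9], who study constrained ARAT games. They treat policies as Young measures. Absolute continuity makes continuation values converge, and additivity ensures that each Young measure enters linearly. Weak limits therefore preserve payoffs, and no de-convexification is needed after the fixed point is found.

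We use one Young measure on whole mixed profiles, which enters linearly in every game. On its own, this only recovers [21]. The new step, Lemma 5, confines the Young measure to one component *before* the fixed point is taken. Convexity, which ARAT provides globally, is then needed only on that component. For logit games we prove that every component is a point. In the counterexample, an ARAT construction forces play toward a weak limit, and one product term makes that limit unattainable.

Lemma 5 draws on Kinoshita's essential components [16]. It also uses the principle of Fryszkowski [12] and Bressan–Colombo [7] that nonatomicity can replace convexity in selection theorems. Subcorrespondences of the Nash correspondence with contractible values were proposed as a tool by Page [22]. Forcing play onto a nonconvex equilibrium component is the strategy of [17, 18], although our construction is different.

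## 2. Selecting connected sets of fixed points

In this section, $\Delta$ is any nonempty compact convex subset of a Hilbert space. Open sets, closures and boundaries are relative to $\Delta$. A map is *Carathéodory* if it is measurable in $x\in X$ and jointly continuous in its other variables.

We use the fixed point index [3, §11]. Let $\varphi:\Delta\to\Delta$ be continuous, and let $O$ be open with no fixed point of $\varphi$ on its boundary. The integer $\operatorname{ind}(\varphi,O)$ has these properties:

- $\operatorname{ind}(\varphi,\Delta)=1$, and a set of nonzero index contains a fixed point.
- The index is additive over finitely many disjoint open subsets of $O$ that together contain all fixed points in $O$.
- The index remains defined and unchanged under sufficiently small uniform perturbations of $\varphi$.

Call $O$ *essential* for $\varphi$ if the index is defined and nonzero.

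**Lemma 5.** Let $(K,d)$ be a compact metric space and let $f:X\times K\times\Delta\to\Delta$ be Carathéodory. There are nonempty compact connected sets $C(x,v)$ of fixed points of $f(x,v,\cdot)$ such that, for each $v\in K$:

(a) the map $x\mapsto\operatorname{dist}(\sigma,C(x,v))$ is measurable for each $\sigma$;

(b) there is a countable set $N_v\subseteq X$ such that $C(x,\cdot)$ is upper hemicontinuous at $v$ for all $x\notin N_v$.

Jumps between components cannot be avoided in general. The lemma arranges that different states jump at different values of $v$.

**Proof.** Call a ball of $\Delta$ *basic* if it is open, has rational radius, and has its center in a fixed countable dense set. Let $\mathcal O$ be the countable family of connected finite unions of basic balls. Call $O\in\mathcal O$ *$k$-good* for $\varphi$ if it is essential and $\|\sigma-\varphi(\sigma)\|<1/k$ on $\overline O$. For fixed $O$ and $k$, this is an open condition on $\varphi$ in the uniform metric.

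*Step 1: every essential open set $O$ contains a $k$-good set.* The fixed points in $O$ form a nonempty compact set. Cover it by finitely many basic balls whose closures lie in
$$O\cap\{\sigma:\|\sigma-\varphi(\sigma)\|<1/k\}.$$
Balls are convex, so the components of their union are finitely many disjoint members of $\mathcal O$. A boundary point of a component lies in $O$ but outside the union, so it is not a fixed point. By additivity, some component is essential, and it is $k$-good.

*Step 2: state-dependent balls in $K$.* Fix a Borel injection $\xi:X\to[1,2]$. Enumerate the pairs $(c_j,\rho_j)$ with $c_j$ in a countable dense subset of $K$ and $\rho_j$ a positive rational. Put
$$B_j(x)=\{v:d(v,c_j)<\xi(x)\rho_j\},\qquad D_j=\{v:d(v,c_j)\le2\rho_j\}.$$
Then $B_j(x)\subseteq D_j$. Let $E(k,j,O)$ be the set of $x$ such that $O$ is $k$-good for $f(x,v,\cdot)$ for every $v\in D_j$.

This set is measurable. Indeed, $x\mapsto f(x,\cdot,\cdot)$ is a Borel map into the space of continuous maps $K\times\Delta\to\Delta$ [2, Theorem 4.55]. Since $D_j$ is compact, $E(k,j,O)$ is the preimage of an open set.

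*Step 3: the construction.* Fix an enumeration of $\mathbb N\times\mathcal O$ and put $O_0(x,v)=\Delta$. For $k\ge1$, take the first pair $(j,O)$ such that
$$v\in B_j(x),\qquad x\in E(k,j,O),\qquad O\subseteq O_{k-1}(x,v),\tag{1}$$
and put $O_k(x,v)=O$. This set is $k$-good for $f(x,v,\cdot)$.

Such a pair exists. By induction $O_{k-1}(x,v)$ is essential, so by Step 1 it contains a $k$-good set $O$. This $O$ remains $k$-good for all parameters within some distance $R>0$ of $v$. Any $j$ with $d(v,c_j)<\rho_j<R/3$ then satisfies (1).

Define
$$C(x,v)=\bigcap_k\overline{O_k(x,v)}.$$
A decreasing intersection of nonempty compact connected sets is nonempty, compact and connected. Every point of $C(x,v)$ is a fixed point, because $O_k(x,v)$ is $k$-good.

For fixed $v$, induction using (1) shows that the countably valued map $x\mapsto O_k(x,v)$ is measurable. Since $\operatorname{dist}(\sigma,C(x,v))=\lim_k\operatorname{dist}(\sigma,O_k(x,v))$, part (a) follows.

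*Step 4: continuity.* Put
$$N_v=\{x:\ \xi(x)\rho_j=d(v,c_j)\text{ for some }j\}.$$
This set is countable because $\xi$ is injective. Fix $x\notin N_v$. The indicator of each $B_j(x)$ is then constant near $v$. Only finitely many pairs precede the one chosen in (1). Hence, by induction on $k$, each map $O_k(x,\cdot)$ is constant on some neighborhood of $v$.

Let $V$ be an open set containing $C(x,v)$. By compactness, $\overline{O_k(x,v)}\subseteq V$ for some $k$. For $v'$ near $v$ we get
$$C(x,v')\subseteq\overline{O_k(x,v')}=\overline{O_k(x,v)}\subseteq V.$$
This proves (b). ∎

Now fix $M>0$ and let
$$K=\{v\in L^\infty(\lambda;\mathbb R^n):\ |v_i|\le M\text{ for all }i\}.$$
With the weak\* topology, $K$ is convex, compact and metrizable.

Let $\mathcal Y$ be the set of *Young measures*: stochastic kernels from $X$ to $\Delta$, modulo equality $\lambda$-a.e. Give $\mathcal Y$ the topology generated by the maps
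$$\nu\mapsto\iint\psi(x,\sigma)\,\nu_x(d\sigma)\,\lambda(dx),$$
where $\psi$ is Carathéodory and $\sup_\sigma|\psi(\cdot,\sigma)|$ is integrable. Then $\mathcal Y$ is a convex, weak\* compact, metrizable subset of the dual of $L^1(\lambda;C(\Delta))$; see [25, Chapter IV] and [9, §3].

**Proposition 6.** Let $f:X\times K\times\Delta\to\Delta$ and $g:X\times K\times\Delta\to[-M,M]^n$ be Carathéodory. There are a measurable $v:X\to[-M,M]^n$ and a stochastic kernel $\nu$ such that, for every $x$, the measure $\nu_x$ is concentrated on a compact connected set of fixed points of $f(x,v,\cdot)$, and
$$v(x)=\int g(x,v,\sigma)\,\nu_x(d\sigma).\tag{2}$$

**Proof.** Let $T(v,\nu)\in K$ denote the right side of (2). We first check that $T$ is continuous. Suppose $(v^m,\nu^m)\to(v,\nu)$. For each $x$,
$$\sup_\sigma|g(x,v^m,\sigma)-g(x,v,\sigma)|\to0.$$
So $T(v^m,\nu^m)-T(v,\nu^m)\to0$ weak\*, by dominated convergence. Also $T(v,\nu^m)\to T(v,\nu)$, by the definition of the topology of $\mathcal Y$.

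Let $D$ be the countable set of atoms of $\lambda$. For $x\in D$, both $\nu_x$ and its barycenter $\bar\nu_x\in\Delta$ depend continuously on $\nu$. Take $C$ from Lemma 5. Let $S(v,\nu)$ be the set of $\mu\in\mathcal Y$ such that
$$\mu_x(C(x,v))=1\ \text{ for a.e. }x\notin D,\qquad \mu_x=\delta_{f(x,v,\bar\nu_x)}\ \text{ for }x\in D.$$
This set is convex. It is nonempty because $C(\cdot,v)$ has a measurable selector, by Lemma 5(a) and [2, Theorems 18.5 and 18.13].

We claim that $S$ has closed graph. Suppose $(v^m,\nu^m,\mu^m)\to(v,\nu,\mu)$ with $\mu^m\in S(v^m,\nu^m)$. The condition on $D$ passes to the limit by continuity. For the other condition, put
$$\psi(x,\sigma)=\mathbf 1_{X\setminus D}(x)\operatorname{dist}(\sigma,C(x,v)).$$
This is a bounded Carathéodory function. The set $N_v\setminus D$ is countable and contains no atom, so it is null. By Lemma 5(b), for a.e. $x$,
$$\int\psi(x,\sigma)\,\mu^m_x(d\sigma)\le\sup_{\sigma\in C(x,v^m)}\psi(x,\sigma)\to0.$$
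Dominated convergence gives $\iint\psi\,d\mu_x\,d\lambda=0$. Hence $\mu\in S(v,\nu)$.

By the Kakutani–Fan–Glicksberg theorem [2, Corollary 17.55], the correspondence $(v,\nu)\mapsto\{T(v,\nu)\}\times S(v,\nu)$ has a fixed point $(v,\nu)$. For $x\in D$, the measure $\nu_x$ is then the Dirac mass at $\bar\nu_x=f(x,v,\bar\nu_x)$. So the conclusion holds outside a Borel null set.

On that null set, replace $\nu_x$ by the Dirac mass at a measurable selector of $C(x,v)$, and define $v(x)$ by (2). This does not change the class of $v$ in $K$. The conclusion now holds everywhere. ∎

## 3. Proofs of Theorems 1 and 2

Choose a dense sequence $(\phi_k)$ in the unit ball of $C(A_i)$. The map $\mu\mapsto(2^{-k}\int\phi_k\,d\mu)_k$ embeds $\mathcal P(A_i)$ affinely and homeomorphically in $\ell^2$. We can therefore regard $\Delta=\prod_i\mathcal P(A_i)$ as a compact convex subset of a Hilbert space.

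The map $U$ is Carathéodory on $X\times K\times\Delta$. To see this, note that $\{q(\cdot\mid x,a):a\in A\}$ is norm compact in $L^1(\lambda)$. So $v^m\to v$ in $K$ implies $U(x,v^m,a)\to U(x,v,a)$ uniformly in $a$. Joint continuity follows because the product of probability measures is weakly continuous.

**Proof of Theorem 1.** Take $M\ge\max_i\|r_i\|_\infty/(1-\beta_i)$, so that $|U_i|\le M$. Define
$$f_i(x,v,\sigma)=\operatorname*{arg\,max}_{\mu\in\mathcal P(A_i(x))}\Big\{U_i(x,v,\mu,\sigma_{-i})-\|\mu-\sigma_i\|^2\Big\}.$$
The maximizer is unique by strict concavity. It is continuous in $(v,\sigma)$ by Berge's theorem.

It is measurable in $x$ by the measurable maximum theorem [2, Theorem 18.19]. That theorem applies because $x\mapsto\mathcal P(A_i(x))$ is measurable: rational mixtures of a pointwise dense sequence of measurable selectors of $A_i(\cdot)$ give a pointwise dense sequence of its selectors.

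The fixed points of $f(x,v,\cdot)$ are exactly $NE(x,v)$. Every equilibrium is clearly a fixed point. Conversely, let $\sigma$ be a fixed point and let $\mu$ be feasible for player $i$. Comparing $\sigma_i$ with $(1-s)\sigma_i+s\mu$ gives
$$U_i(x,v,\mu,\sigma_{-i})-U_i(x,v,\sigma)\le s\|\mu-\sigma_i\|^2\qquad(0<s\le1).$$
Letting $s\to0$ shows that $\sigma_i$ is a best reply. Now apply Proposition 6 with $g=U$. ∎

**Proof of Theorem 2.** Take $v$, $\nu$ and $f$ from the preceding proof, and write $U_J=(U_i)_{i\in J}$. The component carrying $\nu_x$ has a compact convex image under $U_J(x,v,\cdot)$. This image therefore contains $v_J(x)$. Hence the Carathéodory function
$$\|\sigma-f(x,v,\sigma)\|+|U_J(x,v,\sigma)-v_J(x)|$$
has minimum $0$ over $\Delta$ for every $x$. Let $\sigma(x)$ be a measurable minimizer. Then $\sigma(x)\in NE(x,v)$ and $U_J(x,v,\sigma(x))=v_J(x)$.

Let $i\in J$. The bounded function $v_i$ solves the Bellman equation of player $i$'s decision problem against $\sigma_{-i}$, and $\sigma_i$ attains the maximum. So $\sigma_i$ is optimal among all strategies, from every state.

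Let $i\notin J$. The continuation term in $U_i$ does not depend on $a_i$, so $\sigma_i(x)$ maximizes the current reward against $\sigma_{-i}(x)$. Against stationary opponents, player $i$ cannot affect the law of the state process. So $\sigma_i$ is again optimal, and $\sigma$ is an SMPE.

If $|J|=1$, the image of a component is a connected subset of $\mathbb R$. It is therefore convex. ∎

Theorem 2 also contains the unconstrained ARAT theorem on Borel spaces. In an ARAT game, $NE(x,v)$ is convex and $U(x,v,\cdot)$ is affine.

## 4. Logit games

Consider a finite game with payoffs $u_i$, and fix $\tau_i>0$. A *logit equilibrium* is a mixed profile $\sigma$ such that, for each player $i$ and each of his actions $a$,
$$\sigma_i(a)=\frac{e^{z_{i,a}}}{\sum_be^{z_{i,b}}},\qquad z_{i,a}=\frac{u_i(a,\sigma_{-i})}{\tau_i}.\tag{3}$$

**Lemma 7.** Every finite game has only finitely many logit equilibria.

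We need this for every game, not just for generic games, because the auxiliary games depend on the unknown $v$. The proof uses two classical results.

- **Curve selection** [19]. Let $Z\subseteq\mathbb R^d$ be the common zero set of finitely many real-analytic functions, and let $z^0$ be a non-isolated point of $Z$. Then there is a curve $z(t)$, real-analytic near $0$, with $z(0)=z^0$ and $z(t)\in Z\setminus\{z^0\}$ for small $t>0$.
- **Ax's theorem** [4, Theorem 3]. Let $m\ge1$, and let $y_1,\dots,y_m\in t\,\mathbb C[[t]]$ be linearly independent over $\mathbb Q$. Then the field $\mathbb C(y_1,\dots,y_m,e^{y_1},\dots,e^{y_m})$ has transcendence degree at least $m+1$ over $\mathbb C$.

**Proof.** Index the pairs $(i,a)$ by $j=1,\dots,d$. Expected payoffs are polynomial in $\sigma$. Eliminating $\sigma$ from (3) therefore gives a system
$$z_j=R_j(e^{z_1},\dots,e^{z_d}),\qquad j=1,\dots,d.\tag{4}$$
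Each $R_j$ is a rational function. On the positive orthant it is bounded and its denominator is positive. So the solution set $Z\subseteq\mathbb R^d$ of (4) is compact and real-analytic. Since $z$ determines $\sigma$, it suffices to show that $Z$ is finite.

Suppose not. Then $Z$ has a non-isolated point $z^0$. Curve selection gives a nonconstant convergent power series $z(t)=z^0+y(t)$, with $y(0)=0$, that satisfies (4) identically. Relabel the coordinates so that $y_1,\dots,y_m$ is a basis of the $\mathbb Q$-span of $y_1,\dots,y_d$. Then $m\ge1$.

Put $F=\mathbb C(e^{y_1},\dots,e^{y_m})$. Each $y_j$ is a rational linear combination of the basis. Hence a positive integer power of $e^{z_j}=e^{z_j^0}e^{y_j}$ lies in $F$, and $e^{z_j}$ is algebraic over $F$. By (4), each $y_j$ is algebraic over $F$ as well. So $F(y_1,\dots,y_m)$ has transcendence degree at most $m$ over $\mathbb C$. This contradicts Ax's theorem. ∎

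**Proof of Theorem 3.** Take
$$M\ge\max_i\frac{\|r_i\|_\infty+\tau_i\log|A_i|}{1-\beta_i}.$$
For $a\in A_i(x)$, put $z_{i,a}=U_i(x,v,a,\sigma_{-i})/\tau_i$. Define
$$f_i(x,v,\sigma)(a)=\frac{e^{z_{i,a}}}{\sum_{b\in A_i(x)}e^{z_{i,b}}},\qquad g_i(x,v,\sigma)=\tau_i\log\sum_{b\in A_i(x)}e^{z_{i,b}},$$
and let $f_i$ give probability zero to infeasible actions. These maps are Carathéodory, and $|g_i|\le M$.

Apply Proposition 6. By Lemma 7, a connected set of fixed points of $f(x,v,\cdot)$ is a single point. So $\nu_x=\delta_{\sigma(x)}$, where $\sigma(x)=\bar\nu_x$ is measurable. For every $x$ we have
$$\sigma(x)=f(x,v,\sigma(x)),\qquad v(x)=g(x,v,\sigma(x)).\tag{5}$$

Let player $i$ choose the first action, in a fixed order, that attains
$$W_i(x,\epsilon_i)=\max_{a\in A_i(x)}\big\{U_i(x,v,a,\sigma_{-i}(x))+\tau_i\epsilon_i(a)\big\}.$$
By the usual Gumbel formulas and (5), his choice probabilities are $\sigma_i(x)$, and $\mathbb E\,W_i(x,\epsilon_i)=v_i(x)$.

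The opponents' current shocks are independent of player $i$'s information. He therefore faces a Markov decision problem with state $(x,\epsilon_i)$, in which the opponents' actions have law $\sigma_{-i}(x)$. The function $W_i$ solves its Bellman equation, and his strategy attains the maximum. Since $v_i$ is bounded and the shocks are integrable, iterating the Bellman inequality shows that this strategy is optimal among all strategies. ∎

## 5. Proof of Theorem 4

### 5.1 The game

Let $X=\{\mathsf M,\mathsf T,\mathsf W,\mathsf F,\mathsf I\}\times[0,1]$, and let $\lambda$ be normalized Lebesgue measure. Player 1 chooses $a\in\{0,1\}$ and player 2 chooses $b\in\{0,1\}$. All formulas below are affine in each action separately, so we also use $a,b\in[0,1]$ for mixed actions.

Define
$$\Phi(x,z)=e^{-1/z}\sin(x/z)\quad(z>0),\qquad\Phi(x,0)=0.$$
This function is $C^\infty$ on $[0,1]^2$, and all its derivatives vanish at $z=0$. Write $\Phi''$ for its second derivative in the second variable. Taylor's formula gives
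$$\int_0^1\Phi''(x,y)\,(z-y)^+\,dy=\Phi(x,z),\qquad0\le z\le1.\tag{6}$$
Put $L=\max\{2,\sup|\Phi''|\}$ and fix $0<\varepsilon\le1/(10L)$. In particular, $\varepsilon\le1/20$.

For each state $s$, the table specifies the rewards, a controlling action $c\in\{a,b\}$, and a signed measure $k_s$ on $X$.

| State $s$ | $r_1$ | $r_2$ | $c$ | $\int u\,dk_s$ |
|---|---|---|---|---|
| $(\mathsf M,x)$ | $2b-1$ | $2ab-a-b$ | $a$ | $\int_0^1\Phi''(x,y)\,u(\mathsf F,y)\,dy$ |
| $(\mathsf T,x)$ | $0$ | $0$ | $a$ | $\int_0^1\sin((2x-1)y)\,u(\mathsf M,y)\,dy$ |
| $(\mathsf W,x)$ | $b$ | $-xb$ | $b$ | $-\int_0^1u(\mathsf M,y)\,dy$ |
| $(\mathsf F,x)$ | $-xa$ | $0$ | $a$ | $\int_0^1[u(\mathsf T,y)+u(\mathsf W,y)]\,dy$ |
| $(\mathsf I,x)$ | $0$ | $0$ | $a$ | $0$ |

Each $k_s$ has total variation at most $L$. Let $\ell$ be Lebesgue measure on $\{\mathsf I\}\times[0,1]$. Define
$$\kappa_s=k_s-k_s(X)\,\ell,\qquad Q(\cdot\mid s,a,b)=\lambda+\varepsilon c\,\kappa_s.$$
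The measure $\kappa_s$ has total mass zero. Its density with respect to $\lambda$ is smooth in both states and bounded by $5L$. So $Q$ is a transition kernel with a smooth density $q$ satisfying
$$|q-1|\le5L\varepsilon\le\tfrac12.$$
This proves parts 1 and 2 of the theorem. Deleting the term $2ab$ would give an ARAT game.

The design is as follows. On $\mathsf M$, player 2 wants to match player 1. The blocks $\mathsf T$ and $\mathsf W$ turn the payoffs on $\mathsf M$ into an "error" $z$, which can never be zero. The block $\mathsf F$ turns a future error $z$ into oscillations of frequency $1/z$ on $\mathsf M$. These oscillations make the present error much smaller than $z$.

### 5.2 The equilibrium equations have no solution

**Lemma 8.** Let $\delta_1,\delta_2\in(0,\varepsilon]$. There are no measurable functions $a_t,b_t:X\to[0,1]$ and uniformly bounded measurable functions $u_t^1,u_t^2:X\to\mathbb R$, indexed by $t\ge1$, with the following property. For every $t$ and a.e. $s$, the pair $(a_t(s),b_t(s))$ is a Nash equilibrium, with payoffs $(u_t^1(s),u_t^2(s))$, of the game
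$$G_t^i(s,a,b)=r_i(s,a,b)+\delta_i\,c\int u_{t+1}^i\,d\kappa_s.\tag{7}$$

**Proof.** Suppose such functions exist. All pointwise statements below hold almost everywhere.

On $\mathsf I$ we have $u_t^i=0$, so we may replace $\kappa_s$ by $k_s$ in (7). The number $B=\sup_{i,t}\|u_t^i\|_{L^\infty}$ satisfies $B\le1+\varepsilon LB$. Hence $B\le2$. Define
$$z_t=\delta_1\int_0^1\big[u^1_{t+1}(\mathsf T,y)+u^1_{t+1}(\mathsf W,y)\big]\,dy.$$
Then $|z_t|\le4\varepsilon<1$.

Fix $t$, and write $h^i(x)=u^i_{t+2}(\mathsf M,x)$. Put
$$H(\theta)=\int_0^1\sin(\theta y)\,h^1(y)\,dy,\qquad m=-\delta_2\int_0^1h^2(y)\,dy,\qquad\omega=1-\delta_1\int_0^1h^1(y)\,dy.$$
Note that $|m|<1$ and $\tfrac12\le\omega\le2$.

*Step 1: the blocks $\mathsf T$ and $\mathsf W$ at date $t+1$.* At $(\mathsf T,x)$, player 1's payoff is $\delta_1aH(2x-1)$. His equilibrium payoff is therefore $\delta_1H(2x-1)^+$.

At $(\mathsf W,x)$, the payoffs are $b\omega$ and $b(m-x)$. So $b=\mathbf 1_{\{x<m\}}$.

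Since $H$ is odd, integrating over $x$ gives
$$z_t=\frac{\delta_1^2}{2}\int_0^1|H(\theta)|\,d\theta+\delta_1\omega\,m^+.\tag{8}$$
In particular, $z_t\ge0$ for all $t$. Moreover,
$$z_t=0\quad\Longrightarrow\quad h^1=0\text{ a.e. and }m\le0.\tag{9}$$
Indeed, if $z_t=0$, then the entire function $H$ vanishes on $[0,1]$. Its Taylor coefficients give $\int_0^1y^{2k+1}h^1(y)\,dy=0$ for all $k\ge0$. Polynomials in $y^2$ are dense in $C[0,1]$, so $yh^1(y)=0$ a.e.

*Step 2: the block $\mathsf F$ at date $t+3$.* Put $z=z_{t+3}\in[0,1)$. At $(\mathsf F,y)$, player 1's payoff is $a(z-y)$, and player 2's payoff is a multiple of $a$. Hence
$$u^1_{t+3}(\mathsf F,y)=(z-y)^+,\qquad|u^2_{t+3}(\mathsf F,y)|\le2\cdot\mathbf 1_{\{y\le z\}}.$$

*Step 3: the block $\mathsf M$ at date $t+2$.* By Step 2 and (6), the game at $(\mathsf M,x)$ is
$$G^1=2b-1+\delta_1a\,\Phi(x,z),\qquad G^2=2ab-a-b+a\,\gamma(x),$$
where $|\gamma(x)|\le2\varepsilon Lz\le z$. Player 2's gain from choosing $b=1$ rather than $b=0$ is $2a-1$.

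*Case $z=0$.* Here $\Phi(x,z)=\gamma(x)=0$. Suppose that $z_t=0$. By (9), $2b-1=h^1=0$, so $b=\frac12$. Player 2 must then be indifferent, so $a=\frac12$. Thus $h^2=-\frac12$ and $m=\delta_2/2>0$. This contradicts (9). Hence $z_t>0$.

*Case $z>0$.* Here $\Phi(x,z)\ne0$ for all but finitely many $x$. The unique equilibrium is then $a=b=\mathbf 1_{\{\sin(x/z)>0\}}$. So
$$h^1(x)=\operatorname{sgn}\sin(x/z)+\delta_1\Phi(x,z)^+,\qquad|h^2(x)|\le z.$$
Since $|h^1|\ge1$, (9) again gives $z_t>0$.

In this case we also get an upper bound. The primitive $P(y)=\int_0^y\operatorname{sgn}\sin(x/z)\,dx$ takes values in $[0,\pi z]$. For $\theta\in[0,1]$, integration by parts gives
$$\Big|\int_0^1\sin(\theta y)\,P'(y)\,dy\Big|=\Big|P(1)\sin\theta-\int_0^1\theta\cos(\theta y)P(y)\,dy\Big|\le2\pi z.$$
Also $|\Phi(x,z)|\le e^{-1/z}\le z$. Therefore $|H(\theta)|\le8z$ and $|m|\le\varepsilon z$. By (8),
$$z_t\le4\varepsilon^2z+2\varepsilon^2z\le z/2.$$

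*Conclusion.* In both cases $z_t>0$. Since $t$ was arbitrary, the case $z_{t+3}=0$ never occurs. Thus $0<z_t\le z_{t+3}/2$ for all $t$. It follows that
$$0<z_1\le2^{-k}z_{1+3k}\le2^{-k}\qquad\text{for every }k,$$
which is impossible. ∎

### 5.3 Discounted payoffs

Fix an initial distribution. Suppose that $(a_t,b_t)_{t\ge0}$ is a Markov profile against which no Markov deviation is profitable. Let $V_t^i(s)$ be player $i$'s payoff from date $t$ onward, starting at $s$ and discounted to date $t$. Put
$$u_t^i=V_t^i-\beta_i\int V_{t+1}^i\,d\lambda,\qquad\delta_i=\beta_i\varepsilon.$$
These functions are uniformly bounded. Since $\kappa_s$ annihilates constants,
$$r_i(s,a,b)+\beta_i\int V_{t+1}^i\,dQ(\cdot\mid s,a,b)=G_t^i(s,a,b)+\beta_i\int V_{t+1}^i\,d\lambda.$$
In particular, $u_t^i(s)=G_t^i(s,a_t(s),b_t(s))$.

At every date $t\ge1$, the law of the state dominates $\lambda/2$. Suppose that some pure action improved a player's payoff in $G_t(s,\cdot,\cdot)$ on a set of states of positive $\lambda$-measure. Playing that action on this set at date $t$, and changing nothing else, would be a profitable Markov deviation.

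So $(a_t(s),b_t(s))$ is an equilibrium of (7) for all $t\ge1$ and a.e. $s$. This contradicts Lemma 8 and proves part 3.

### 5.4 Average payoffs

Fix a stationary profile $(a,b)$, and let $c(s)$ be its controlling mixed action. The measure $\varepsilon\kappa_s$ has total variation at most $2\varepsilon L<1$. By the contraction principle, there are bounded measurable functions $u^i$ with
$$u^i(s)=r_i(s,a(s),b(s))+\varepsilon c(s)\int u^i\,d\kappa_s.$$
Define $G^i$ by (7), with $\delta_i=\varepsilon$ and $u^i_{t+1}=u^i$. For all actions,
$$r_i+\int u^i\,dQ=G^i+\int u^i\,d\lambda.\tag{10}$$

Let $(a',b')$ be any stationary profile. Since $Q\ge\lambda/2$, its state process is uniformly ergodic, with an invariant law $\mu'\ge\lambda/2$. Integrating (10) against $\mu'$ shows that player $i$'s average reward under $(a',b')$ equals
$$\int u^i\,d\lambda+\int\big[G^i(s,a'(s),b'(s))-u^i(s)\big]\,\mu'(ds).$$
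The second term vanishes when $(a',b')=(a,b)$.

A unilateral improvement in $G^i$ on a set of positive measure would make that term positive. So if $(a,b)$ were an equilibrium, $(a(s),b(s))$ would be an equilibrium of $G(s,\cdot,\cdot)$ for a.e. $s$. This contradicts Lemma 8 for constant sequences and proves part 4. ∎
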